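# Fast Learning Requires Good Quantum Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a quantum algorithm that learns an $n$-bit parity from a stream of random examples needs either $(1/10-o(1))n^2$ qubits of memory or $2^{\Omega(n)}$ examples. The best previous bound was $\Omega(n)$ qubits, due to Liu, Raz and Zhan, who left the gap as an open problem. Our bound is optimal up to the constant factor. It holds over every finite field, and also for the easier task of distinguishing the examples from random. We further prove that learning parities of weight $w$ needs $\Omega(nw)$ qubits or $2^{\Omega(w)}$ examples. One step of the proof resembles the adaptive conditioning argument of Jain and Zhang for quantum one-way communication, with a resolvent identity in place of the chain rule for mutual information.

## 1. Introduction

In *parity learning*, a secret $x\in\mathbb F_2^n$ is chosen at random. A learner sees a stream of samples $(a_t,\,a_t\cdot x)$, with the $a_t$ independent and uniform, and must find $x$. Gaussian elimination does this with $n^2/4+O(n)$ bits of memory and polynomially many samples. Exhaustive search does it with $O(n)$ bits and exponentially many samples.

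### 1.1 Previous results

**Classical memory.** Raz [Raz16], answering a question of Steinhardt, Valiant and Wager [SVW16], proved that for every $c<1/20$ a learner with $cn^2$ bits needs $2^{\Omega(n)}$ samples. Garg, Raz and Tal [GRT18] extended this to all learning problems given by two-source extractors. Optimizing their Theorem 1 for parity allows any $c<1/12$. For secrets of Hamming weight $w\le n/2$, a classical learner needs $\Omega(nw)$ bits or $2^{\Omega(w)}$ samples [KRT17, GRT18].

**Quantum memory.** Classical space bounds do not transfer automatically. Quantum memory can save exponential space on classical streams [GKKRW07, ZZN+26], even on streams in random order [BDJ26].

To our knowledge, the best bound for parity learning is that of Liu, Raz and Zhan [LRZ23]: a learner needs $\Omega(n^2)$ classical bits, or $\Omega(n)$ qubits, or $2^{\Omega(n)}$ samples. This does not rule out a learner with $O(n)$ qubits and polynomially many samples. They identify obstacles to a quadratic bound and pose closing the gap as an open question.

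### 1.2 New results

We close this gap. We work over any finite field $\mathbb F_q$, and logarithms are to base 2. An *$(S,T)$-learner* reads $T$ samples in one pass and keeps $S$ qubits between samples. Its computation is otherwise unrestricted (see Section 2).

**Theorem 1.** For every $0<\alpha<1/20$ there is an $n_0$ such that the following holds for all $n\ge n_0$ and all prime powers $q$. Let $x$ be uniform in $\mathbb F_q^n$, and let
$$S\le\left(\tfrac1{10}-2\alpha\right)n^2\log q,\qquad T\le q^{\alpha n}.$$
Then every $(S,T)$-learner

1. outputs $x$ with probability at most $q^{-\alpha n}$;
2. for each fixed $s\ne0$, outputs $s\cdot x$ with probability at most $1/q+q^{-\alpha n}$;
3. distinguishes its samples from independent uniform elements of $\mathbb F_q^n\times\mathbb F_q$ with advantage at most $q^{-\alpha n}$.

The constant $1/10$ improves on the constants above even for classical learners. A learner can add noise to its own samples, so the theorem also covers learning parity with noise and learning with errors modulo a prime.

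Part 3 applies to Raz's bounded-storage encryption scheme, which encrypts a bit $\beta$ as $(a,\,a\cdot x+\beta)$. The scheme remains secure for exponentially many uses against adversaries with $cn^2$ qubits, for any $c<1/10$.

The next theorem describes what a quantum memory can know about the secret. For an affine subspace $C\subseteq\mathbb F_q^n$, let $u_C=|C|^{-1}\sum_{x\in C}|x\rangle\langle x|$. Let $\mathcal K_k$ be the convex hull of the states $u_C\otimes\phi$, where $C$ has codimension at most $k$ and $\phi$ is any state of the memory. In such a state, the memory knows at most $k$ classical linear equations about $x$.

**Theorem 2.** Let $n\ge80$, $S\le\frac1{20}n^2\log q$ and $T\le q^{n/40}$, and let $x$ be uniform. The joint state of $x$ and the final memory of any $(S,T)$-learner is within trace distance $2q^{-n/40}$ of $\mathcal K_k$, where
$$k=\left\lceil \frac{2S}{n\log q}\right\rceil .$$

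For comparison, simply storing samples retains about $S/(n\log q)$ equations.

**Theorem 3.** Let $x$ be uniform among the vectors of weight $w$ in $\mathbb F_2^n$. Let $2\le K\le n/(2w)$ satisfy $w\log K\ge50$. If
$$S\le\frac{nw\,(\log K)^2}{100K},\qquad T\le K^{w/20},$$
then every $(S,T)$-learner outputs $x$ with probability at most $3K^{-w/20}$.

Taking $K=2$ gives $\Omega(nw)$ qubits or $2^{\Omega(w)}$ samples, for $50\le w\le n/4$. Taking $K=w^{0.01}$ gives $\Omega(nw^{0.99})$ qubits or $w^{\Omega(w)}$ samples, for large $w\le n^{0.9}$. Both match the classical bounds stated in [GRT18].

### 1.3 The idea

Jain and Zhang [JZ09] showed that, under product distributions, a short quantum message yields a large, nearly monochromatic classical rectangle. Their argument is by adaptive conditioning. If no large rectangle works, then after any short sequence of classical answers there is typically a further question whose answer the message helps to predict. Conditioning on these answers one at a time produces a chain that is too long for the dimension of the message.

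We also compare a quantum state with classical conditioning, with affine subspaces as the rectangles and linear forms as the questions. The *value* of an affine subspace $C$ is the success probability of the rest of the computation when $x$ is uniform in $C$ and the memory holds the best possible quantum state for $C$. Call $C$ *critical* if forgetting any part of its equations lowers the value by at least $\varepsilon$. For a critical $C$, every partial list of its equations can be extended by another equation that matters. This gives a chain whose length is the codimension of $C$.

Jain and Zhang charge each link of their chain $\mathrm{poly}(\varepsilon)$ bits of mutual information. We need $\varepsilon<1/T$, which is exponentially small, so that accounting gives nothing here. We instead write each link as an exact resolvent identity and sum over all chains by Parseval's identity. This shows that there are few critical subspaces (Lemma 5).

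We then follow a classical walk that adds random equations and forgets one whenever it holds too many. Forgetting costs almost no value unless the current subspace is critical. An argument of Raz shows that the walk is very unlikely to visit any given subspace (Lemma 6), and a union bound finishes the proof. The learner's state is never measured or truncated, which avoids the obstacles described in [LRZ23].

## 2. Preliminaries

We write $\|A\|$ for the operator norm and $\|A\|_p=(\operatorname{tr}|A|^p)^{1/p}$ for the Schatten norm. We use $\|A\|\le\|A\|_p$ and $\|AB\|_p\le\|A\|_p\|B\|$. Trace distance is $\frac12\|\rho-\tau\|_1$. Fix a nontrivial additive character $\chi$ of $\mathbb F_q$.

### The model

The secret $x\in\mathbb F_q^n$ has a prior distribution $\mu$. An $(S,T)$-learner has a memory of dimension $d\le2^S$ and an initial state independent of $x$. On receiving the $t$-th sample $(a,b)$, it applies an arbitrary quantum channel $\Phi_{t,a,b}$ to the memory. After $T$ samples it performs an arbitrary measurement. Classical memory counts toward $S$, and workspace used within a single step is free.

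Let $\rho_x$ be the final memory state when the secret is $x$, averaged over the samples. A *test* is a family $H=(H_x)_{x\in\mathbb F_q^n}$ of $d\times d$ matrices with $0\le H_x\le I$.

### Flats

A *flat* is a nonempty affine subspace $C\subseteq\mathbb F_q^n$. Let $V(C)$ be the linear space of all $s$ such that $s\cdot x$ is constant on $C$. Its dimension is $\operatorname{codim}C$. For a test $H$, define
$$H[C]=\frac{q^n}{|C|}\sum_{x\in C}\mu(x)H_x,\qquad \widehat H(s)=\sum_x\mu(x)\chi(s\cdot x)H_x .$$
Then $0\le H[C]\le q^{\operatorname{codim}C}I$. When $\mu$ is uniform, $H[C]$ is the average of $H_x$ over $C$.

For any $c\in C$, the sum $\sum_{s\in V(C)}\chi(s\cdot(x-c))$ equals $q^n/|C|$ if $x\in C$ and is zero otherwise. Hence
$$H[C]=\sum_{s\in V(C)}\chi(-s\cdot c)\,\widehat H(s).\tag{1}$$

### The prior

We need only one property of $\mu$. For $p\ge2$, call $\mu$ *$(p,\theta)$-spread* if every family $(G_x)$ of square matrices of a common size satisfies
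$$\Big(\mathbb E_{s}\Big\|\sum_x\mu(x)\chi(s\cdot x)G_x\Big\|_p^p\Big)^{1/p}\le\theta\,\max_x\|G_x\|_p ,\tag{2}$$
where $s$ is uniform in $\mathbb F_q^n$.

**Lemma 4.**

(a) The uniform distribution on $\mathbb F_q^n$ is $(2,q^{-n/2})$-spread.

(b) For every $p\ge2$, the uniform distribution on the weight-$w$ vectors of $\mathbb F_2^n$ is $(p,(pw/n)^{w/2})$-spread.

*Proof.* (a) By orthogonality of characters, the square of the left side of (2) equals $\sum_x\mu(x)^2\|G_x\|_2^2$. This is at most $q^{-n}\max_x\|G_x\|_2^2$.

(b) This is matrix hypercontractivity, derived as in [BRW08]. Ball, Carlen and Lieb [BCL94] proved that for $p\ge2$ and all matrices $A,B$,
$$\Big(\tfrac12\|A+B\|_p^p+\tfrac12\|A-B\|_p^p\Big)^{2/p}\le\|A\|_p^2+(p-1)\|B\|_p^2 .$$
For a matrix-valued function $F$ on a Boolean cube, put $N(F)=(\mathbb E_s\|F(s)\|_p^p)^{1/p}$. Write $F(s)=F_0(s')+(-1)^{s_n}F_1(s')$, where $s=(s',s_n)$. Applying the inequality to $A=\bigoplus_{s'}F_0(s')$ and $B=\bigoplus_{s'}F_1(s')$ gives
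$$N(F)^2\le N(F_0)^2+(p-1)N(F_1)^2 .$$
By induction on $n$, the function $F(s)=\sum_x(-1)^{s\cdot x}Y_x$ satisfies $N(F)^2\le\sum_x(p-1)^{|x|}\|Y_x\|_p^2$. Taking $Y_x=\mu(x)G_x$ gives (2) with $\theta^2=(p-1)^w/\binom nw\le(pw/n)^w$. ∎

Part (b) is used only for Theorem 3. For Theorems 1 and 2 the reader may take $p=2$ throughout.

In Sections 3–5, fix a $(p,\theta)$-spread prior $\mu$, an integer $1\le m\le n$, and a real number $\varepsilon>0$.

## 3. Few flats are critical

A flat $C$ of codimension $m$ is *critical* for a test $H$ if
$$\|H[C]\|\ge\|H[C']\|+\varepsilon\quad\text{for every flat }C'\supsetneq C .$$

**Lemma 5.** For every test $H$, the number of critical flats is at most
$$\frac{2d}{\varepsilon}\Big(q^{\,n+2+(p-1)m}\,(2\theta/\varepsilon)^p\Big)^m .$$

For the uniform prior, the factor $\theta^2=q^{-n}$ cancels $q^n$. The bound is then independent of $n$ and linear in the memory dimension $d$.

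*Proof.* For a flat $C$ and $z\in\mathbb C$, define
$$R_C(z)=\begin{cases}(zI-H[C])^{-1}&\text{if }\operatorname{Re}z\ge\|H[C]\|+\varepsilon/2,\\[2pt] 0&\text{otherwise.}\end{cases}$$
Since $H[C]$ is Hermitian, $\|R_C(z)\|\le2/\varepsilon$ for all $z$.

A *chain* of length $j$ is a sequence $\omega=(s_1,b_1,\dots,s_j,b_j)$, where $s_1,\dots,s_j\in\mathbb F_q^n$ are linearly independent and $b_i\in\mathbb F_q$. It defines flats
$$C_i=\{x: s_1\cdot x=b_1,\ \dots,\ s_i\cdot x=b_i\},\qquad 0\le i\le j,$$
with $C_0=\mathbb F_q^n$. We say that it *ends at* $C_j$. Associate with it the matrix
$$A_\omega(z)=R_{C_0}(z)\widehat H(s_1)\;R_{C_1}(z)\widehat H(s_2)\cdots R_{C_{j-1}}(z)\widehat H(s_j).$$
The empty chain has $A_\omega=I$.

**Step 1: the total weight of all chains is small.** For any matrix $B$, apply (2) with $G_x=BH_x$. Since $\|BH_x\|_p\le\|B\|_p$, we get
$$\sum_{s\in\mathbb F_q^n}\|B\widehat H(s)\|_p^p\le q^n\theta^p\|B\|_p^p .$$
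Fix $z$ and a chain $\omega$ of length $j$, and take $B=A_\omega(z)R_{C_j}(z)$. This matrix does not depend on the next pair $(s_{j+1},b_{j+1})$, and there are $q$ choices of $b_{j+1}$. So the one-step extensions $\omega'$ of $\omega$ satisfy
$$\sum_{\omega'}\|A_{\omega'}(z)\|_p^p\le q^{n+1}(2\theta/\varepsilon)^p\,\|A_\omega(z)\|_p^p .$$
Since $\|I\|_p^p=d$, induction gives, for every $z\in\mathbb C$,
$$\sum_{\omega\text{ of length }m}\|A_\omega(z)\|_p^p\le d\,\big(q^{n+1}(2\theta/\varepsilon)^p\big)^m.\tag{3}$$

**Step 2: the chains ending at a critical flat have large weight.** Let $C$ be critical, fix $c\in C$, and put $\lambda=\|H[C]\|$. Since $H[C]\ge0$, there is a unit vector $\psi$ with $H[C]\psi=\lambda\psi$. For any flat $C'\supsetneq C$, equation (1) gives
$$(\lambda I-H[C'])\psi=(H[C]-H[C'])\psi=\sum_{s\in V(C)\setminus V(C')}\chi(-s\cdot c)\widehat H(s)\psi .$$
By criticality, $R_{C'}(\lambda)$ is the inverse of $\lambda I-H[C']$. Therefore
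$$\psi=\sum_{s\in V(C)\setminus V(C')}\chi(-s\cdot c)\,R_{C'}(\lambda)\widehat H(s)\,\psi .\tag{4}$$

We apply (4) adaptively. First use it with $C'=\mathbb F_q^n$. In the term indexed by $s_1$, expand the rightmost $\psi$ by (4) with $C'=\{x:s_1\cdot x=s_1\cdot c\}$. Continue in this way, each time taking $C'$ to be the flat through $c$ cut out by the forms chosen so far. Each new form lies outside the span of the earlier ones, and $C'$ strictly contains $C$ until $m$ forms have been chosen. After $m$ rounds,
$$\psi=\sum_{\omega\in\Omega(C)}\chi(-b_1-\dots-b_m)\,A_\omega(\lambda)\,\psi ,$$
where $\Omega(C)$ is the set of chains of length $m$ ending at $C$.

These chains correspond to the ordered bases of $V(C)$, so $|\Omega(C)|\le q^{m^2}$. Taking norms gives $1\le\sum_{\omega\in\Omega(C)}\|A_\omega(\lambda)\|_p$. By Hölder's inequality,
$$\sum_{\omega\in\Omega(C)}\|A_\omega(\lambda)\|_p^p\ge q^{-(p-1)m^2}.\tag{5}$$

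**Step 3: averaging over $z$.** The number $\lambda$ depends on $C$, so (3) and (5) cannot yet be compared. Let $D$ be the open disc of radius $\varepsilon/2$ around $\lambda$. For $z\in D$ and $C'\supsetneq C$, we have $\operatorname{Re}z>\|H[C']\|+\varepsilon/2$. Hence, for $\omega\in\Omega(C)$, the function $A_\omega$ is bounded and holomorphic on $D$, and $A_\omega(\lambda)$ equals its average over $D$.

Since $\varepsilon\le\lambda\le q^m$, the disc $D$ lies in the rectangle
$$Q=\{z:\ \varepsilon/2\le\operatorname{Re}z\le q^m+\varepsilon/2,\ \ |\operatorname{Im}z|\le\varepsilon/2\}.$$
This rectangle has area $q^m\varepsilon$ and does not depend on $C$. By (5) and the convexity of $\|\cdot\|_p^p$,
$$q^{-(p-1)m^2}\le\frac4{\pi\varepsilon^2}\int_Q\ \sum_{\omega\in\Omega(C)}\|A_\omega(z)\|_p^p\ d^2z .$$
The sets $\Omega(C)$ are disjoint for distinct $C$. Summing over the $N$ critical flats and applying (3) gives
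$$N\,q^{-(p-1)m^2}\le\frac{4q^m}{\pi\varepsilon}\;d\,\big(q^{n+1}(2\theta/\varepsilon)^p\big)^m .$$
Since $4/\pi<2$, the lemma follows. ∎

## 4. Walks on subspaces

The next lemma is the argument Raz used for affine branching programs [Raz16]. We include the proof.

Consider the following process, starting from $V_0=\{0\}$. At step $t=1,\dots,T$, a uniform $a_t\in\mathbb F_q^n$ is drawn independently of the past, and we set $V_t^+=V_{t-1}+\langle a_t\rangle$. Then a subspace $V_t\subseteq V_t^+$ of dimension less than $m$ is chosen by an arbitrary, possibly randomized, rule.

**Lemma 6.**

(a) For each fixed $s\neq0$, we have $\Pr[s\in V_T]\le Tq^{m-n}$.

(b) For each fixed $m$-dimensional subspace $U$, we have $\Pr[V_t^+=U\text{ for some }t]\le(Tq^{3m/2-n})^m$.

*Proof.* (a) If $s\in V_T$, then $s\in V_t^+\setminus V_{t-1}$ for some $t$. This forces $a_t\in V_{t-1}+\langle s\rangle$, which has probability at most $q^{m-n}$ at each step.

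(b) Call $t$ an *$i$-step* if $\dim(V_{t-1}\cap U)=i$ and $a_t\in V_{t-1}+U$. When $\dim(V_{t-1}\cap U)=i$, the space $V_{t-1}+U$ has dimension at most $2m-1-i$. So, conditioned on any past, $t$ is an $i$-step with probability at most $q^{2m-1-i-n}$.

Passing from $V_{t-1}$ to $V_t^+$ raises the dimension of the intersection with $U$ by at most one, and raises it only if $a_t\in V_{t-1}+U$. Passing from $V_t^+$ to $V_t$ cannot raise it. So if some $V_t^+$ equals $U$, there are times $t_0<\dots<t_{m-1}$ such that each $t_i$ is an $i$-step. By a union bound over these times, the probability is at most
$$T^m\prod_{i=0}^{m-1}q^{2m-1-i-n}=T^mq^{(3m^2-m)/2-nm}\le(Tq^{3m/2-n})^m .\qquad∎$$

## 5. The main inequality

Define
$$\Gamma=T\,q^{(p+1/2)m+3}\,(2\theta/\varepsilon)^p,\qquad \Delta=T\varepsilon+\frac{2^{S+1}T}{\varepsilon}\,\Gamma^m .\tag{6}$$

**Proposition 7.** For every $(S,T)$-learner and every test $H$, there is a random flat $C$ of codimension less than $m$ such that
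$$\sum_x\mu(x)\operatorname{tr}(H_x\rho_x)\le\mathbb E\,\|H[C]\|+\Delta .$$
Moreover, $\Pr[s\in V(C)]\le Tq^{m-n}$ for every $s\ne0$.

*Proof.* **Pulling the test back in time.** Define
$$H^T_x=H_x,\qquad H_x^{t-1}=\mathbb E_a\,\Phi^*_{t,a,a\cdot x}(H^t_x),$$
where $\Phi^*$ denotes the adjoint of $\Phi$. Adjoints of channels are positive and unital, so each $H^t$ is a test. These tests are not random: they depend only on the learner and on $H$.

Put $f_t(C)=\|H^t[C]\|$. If $\sigma$ is the initial state of the learner, then
$$\sum_x\mu(x)\operatorname{tr}(H_x\rho_x)=\operatorname{tr}\big(\sigma H^0[\mathbb F_q^n]\big)\le f_0(\mathbb F_q^n).\tag{7}$$

For a flat $C$, let $C_{a,b}=\{x\in C:a\cdot x=b\}$. Splitting the sum that defines $H^{t-1}[C]$ according to the value of $a\cdot x$ gives
$$H^{t-1}[C]=\mathbb E_a\sum_{b:\,C_{a,b}\neq\emptyset}\frac{|C_{a,b}|}{|C|}\ \Phi^*_{t,a,b}\big(H^t[C_{a,b}]\big).$$
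For $B\ge0$ we have $0\le\Phi^*(B)\le\|B\|I$. Therefore
$$f_{t-1}(C)\le\mathbb E_a\sum_{b:\,C_{a,b}\neq\emptyset}\frac{|C_{a,b}|}{|C|}\,f_t(C_{a,b}).\tag{8}$$

**A classical walk.** Start from $C_0=\mathbb F_q^n$. At step $t$, do the following.

1. Draw $a_t$ uniformly. Draw $b_t$, taking the value $b$ with probability $|(C_{t-1})_{a_t,b}|/|C_{t-1}|$. Set $C_t^+=(C_{t-1})_{a_t,b_t}$.
2. If $\operatorname{codim}C_t^+<m$, set $C_t=C_t^+$. Otherwise, let $C_t$ maximize $f_t$ among the flats that strictly contain $C_t^+$.

Every $C_t$ has codimension less than $m$. The spaces $V_t=V(C_t)$ and $V_t^+=V(C_t^+)$ form a process of the kind considered in Section 4.

By (8), $\mathbb Ef_{t-1}(C_{t-1})\le\mathbb Ef_t(C_t^+)$. Let $\mathcal B_t$ be the event that $C_t^+$ has codimension $m$ and is critical for $H^t$. Outside $\mathcal B_t$, the choice of $C_t$ gives $f_t(C_t^+)\le f_t(C_t)+\varepsilon$. On $\mathcal B_t$, we still have $f_t(C_t^+)\le q^m$. Summing over $t$ gives
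$$f_0(\mathbb F_q^n)\le\mathbb Ef_T(C_T)+T\varepsilon+q^m\sum_{t=1}^T\Pr[\mathcal B_t].\tag{9}$$

**The union bound.** The set of flats that are critical for $H^t$ is fixed before the walk starts. Lemmas 5 and 6(b) therefore give
$$q^m\Pr[\mathcal B_t]\le q^m\cdot\frac{2d}\varepsilon\Big(q^{n+2+(p-1)m}(2\theta/\varepsilon)^p\Big)^m\big(Tq^{3m/2-n}\big)^m=\frac{2d}{\varepsilon}\,\Gamma^m .$$
Combine this with (7), (9) and $d\le2^S$, and take $C=C_T$. The last assertion of the proposition is Lemma 6(a). ∎

**Corollary 8.** Every $(S,T)$-learner outputs $x$ with probability at most $q^{m-1}\max_x\mu(x)+\Delta$.

*Proof.* Let $(H_x)$ be the learner's final measurement, so that $\sum_xH_x\le I$. Then $H[C]\le q^{m-1}\max_x\mu(x)\cdot I$ for every flat $C$ of codimension less than $m$. Apply Proposition 7. ∎

**Corollary 9.** Let $\mu$ be uniform. For every $(S,T)$-learner, the following hold.

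(a) The state $\rho=q^{-n}\sum_x|x\rangle\langle x|\otimes\rho_x$ is within trace distance $\Delta$ of $\mathcal K_{m-1}$.

(b) For fixed $s\ne0$, the learner outputs $s\cdot x$ with probability at most $1/q+Tq^{m-n}+\Delta$.

(c) The learner distinguishes its samples from uniform pairs with advantage at most $T(2\Delta+q^{m-1-n})$.

*Proof.* (a) Identify a test $H$ with the operator $\sum_x|x\rangle\langle x|\otimes H_x$. Both $\rho$ and every $\tau\in\mathcal K_{m-1}$ are block diagonal in $x$, so their trace distance is $\max_H\operatorname{tr}H(\rho-\tau)$. Also $\max_\phi\operatorname{tr}H(u_C\otimes\phi)=\|H[C]\|$.

The set of tests and the set $\mathcal K_{m-1}$ are compact and convex. By the minimax theorem and Proposition 7,
$$\min_{\tau\in\mathcal K_{m-1}}\max_H\operatorname{tr}H(\rho-\tau)=\max_H\Big(\operatorname{tr}H\rho-\max_{\operatorname{codim}C<m}\|H[C]\|\Big)\le\Delta .$$

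(b) Let $(E_b)_{b\in\mathbb F_q}$ be the final measurement, and put $H_x=E_{s\cdot x}$. If $s\notin V(C)$, then $s\cdot x$ is uniform on $C$, so $H[C]=I/q$. In every case $\|H[C]\|\le1$. Apply both assertions of Proposition 7.

(c) In hybrid $t$, let the first $t$ samples be real and the rest be uniform pairs. We compare hybrids $t-1$ and $t$.

After $t-1$ real samples, the joint state of the secret and the memory is within $\Delta$ of some $\tau\in\mathcal K_{m-1}$. This is trivial for $t=1$. For $t>1$ it follows from (a), since $\Delta$ increases with $T$.

Consider two channels on this joint state. One appends a real sample and discards $x$. The other appends a uniform pair and discards $x$. On the input $u_C\otimes\phi$, their outputs agree conditioned on any $a\notin V(C)$. So on $\tau$ the outputs are within $q^{m-1-n}$ of each other, and on the true state they are within $2\Delta+q^{m-1-n}$.

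The remaining steps are the same in both hybrids and do not involve $x$. Summing over $t$ proves (c). ∎

## 6. Proofs of the theorems

For the uniform prior, Lemma 4(a) lets us take $p=2$ and $\theta=q^{-n/2}$. Since $4\le q^2$, definition (6) gives
$$\Gamma\le T\varepsilon^{-2}q^{5m/2+5-n}.\tag{10}$$

**Proof of Theorem 1.** Take $m=\lceil n/5\rceil$ and $\varepsilon=q^{-4\alpha n}$. Then $5m/2\le n/2+2$, so (10) gives
$$\Gamma\le q^{-(1/2-9\alpha)n+7}.$$
The right side is at most 1 for $n\ge140$. Using $m\ge n/5$,
$$\frac{2^{S+1}T}\varepsilon\,\Gamma^m\le2\,q^{(1/10-2\alpha)n^2+5\alpha n}\;q^{-(1/10-9\alpha/5)n^2+7n/5}\le2\,q^{-\alpha n^2/5+2n}.$$
Also $T\varepsilon\le q^{-3\alpha n}$. Hence $\Delta\le2q^{-3\alpha n}$ once $n$ is large in terms of $\alpha$ alone.

We also have $q^{m-1-n}\le q^{-4n/5}\le q^{-3\alpha n}$. Corollaries 8, 9(b) and 9(c) now bound the three quantities in the theorem by
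$$3q^{-3\alpha n},\qquad \frac1q+q^{1-3n/4}+2q^{-3\alpha n},\qquad 5q^{-2\alpha n},$$
respectively. For large $n$, uniformly in $q\ge2$, these are at most the stated bounds. ∎

**Proof of Theorem 2.** Take $m=k+1$ and $\varepsilon=q^{-n/20}$. Since $n\ge80$, we have $m\le n/10+2\le n/8$. By (10),
$$\Gamma\le q^{n/40+n/10+5n/16+5-n}=q^{-9n/16+5}\le q^{-n/2}.$$
The definition of $k$ gives $2^S\le q^{nk/2}$. Therefore
$$\Delta\le q^{-n/40}+2q^{3n/40}q^{-n/2}\le2q^{-n/40}.$$
Apply Corollary 9(a). ∎

**Proof of Theorem 3.** Put $q=2$, $L=w\log K\ge50$ and $p=n/(Kw)\ge2$. By Lemma 4(b), the prior is $(p,2^{-L/2})$-spread. The hypotheses become $S\le pL^2/100$ and $T\le2^{L/20}$.

Take $\varepsilon=2^{-L/10}$ and $m=\lfloor L/10\rfloor$. Then $2L/25\le m\le n$. From (6), using $p\ge2$ and $L\ge50$,
$$\log\Gamma\le\frac L{20}+\Big(p+\frac12\Big)\frac L{10}+3+p\Big(1-\frac{2L}5\Big)\le p\Big(\frac52-\frac L4\Big)\le-\frac{pL}5 .$$
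The logarithm of the second term of $\Delta$ is therefore at most
$$1+\frac{pL^2}{100}+\frac{3L}{20}-\frac{2pL^2}{125}\ \le\ 1+0.15L-0.012L^2\ \le\ -\frac L{20}.$$
Since $T\varepsilon\le2^{-L/20}$, we get $\Delta\le2\cdot2^{-L/20}$.

Finally, $\binom nw\ge(n/w)^w\ge2^L$. By Corollary 8, the success probability is at most
$$2^{L/10-L}+\Delta\le3\cdot2^{-L/20}=3K^{-w/20}.\qquad∎$$

## 7. What remains open

Our results concern classical samples read in one pass, as in [Raz16, LRZ23]. The proof uses the linear structure of the samples through identity (1), so it does not give a quantum version of the bound of [GRT18] for arbitrary extractor matrices. For parity learning with $2^{o(n)}$ samples, the optimal leading constant in the memory bound lies between $1/10$ and $1/4$, and we do not determine it.
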